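# Mixing time of the $ax+b$ Markov chain with an arbitrary multiplier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime and let $a\in\mathbb F_p^\times$ have order $t$. Consider the chain $X_{n+1}=aX_n+b_n$ on $\mathbb F_p$, where the $b_n$ are independent integers with a common finitely supported law. An estimate of Konyagin from 1992 gives mixing in $(\log p)^{2+o(1)}$ steps when $t$ is large. We show that for every large $p$ and every $a$ the mixing time equals
$$\ell\,p^{2/\ell},\qquad \ell=\min\{\varphi(t),\log p\},$$
up to a bounded power of $\log 3\ell$. This replaces Konyagin's exponent $2$ by the optimal exponent $1$, both for the chain and for Waring's problem modulo $p$. The proof uses a covolume inequality that resembles the relation between entropy and Mahler measure developed by Breuillard and Varjú and by Feng and Feng. We also prove cutoff for most multipliers, for all primes outside a set with convergent sum of reciprocals, without assuming the Riemann hypothesis.

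## 1. Introduction

### 1.1. Background and our main results

Fix a finitely supported probability measure $\mu$ on $\mathbb Z$ that is not a point mass. Given a prime $p$ and $a\in\mathbb F_p^\times$, the *$ax+b$ chain* is defined by
$$X_0=0,\qquad X_{n+1}=aX_n+b_n,$$
where $b_0,b_1,\dots$ are independent with law $\mu$. The law $\nu_n$ of $X_n$ is that of $\sum_{k<n}b_ka^k$, so it is a finite field counterpart of a homogeneous self-similar measure. The total variation distance from $\nu_n$ to the uniform measure is nonincreasing in $n$. The *mixing time* $T(\delta)$ is the first $n$ at which this distance is at most $\delta$, and we write $T=T(1/4)$. Below, $c$ and $C$ denote positive constants that depend only on $\mu$ unless stated otherwise.

Since $\nu_n$ has at most $|\operatorname{supp}\mu|^n$ atoms,
$$T\ge c\log p. \tag{1.1}$$
This is far from the truth when $a$ has small multiplicative order. For instance, $T$ is of order $p^2$ when $a=1$. The basic question is whether small order is the only obstruction.

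**Question 1.1.** Is $T=(\log p)^{1+o(1)}$ for every prime $p$ and every $a\in\mathbb F_p^\times$ of order at least $\log p$?

Chung, Diaconis and Graham [5] studied $a=2$ with $\mu$ uniform on $\{-1,0,1\}$. They proved that $O(\log p\log\log p)$ steps suffice for every odd modulus, and that this is sharp for moduli $2^k-1$. For a fixed integer multiplier, Eberhard and Varjú [7] proved cutoff for almost all moduli.

Much less is known when $a$ varies with $p$. Konyagin [10] used Dobrowolski's bound on Mahler measures to estimate the Fourier coefficients of $\nu_n$. His estimate gives
$$T\le(\log p)^{2+o(1)}$$
when the order of $a$ is at least $(\log p)^{1+\varepsilon}$; see [4]. To our knowledge, the exponent $2$ has since been lowered only after discarding exceptional primes or multipliers. Breuillard and Varjú [2] reformulated Lehmer's conjecture in terms of the subset sums of $1,a,\dots,a^n$, with $n\asymp\log p$, for almost all primes. In [4] they proved cutoff for most $p$ and most $a$, assuming the Riemann hypothesis for Dedekind zeta functions. They also obtained weaker unconditional bounds.

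Our main theorem answers Question 1.1 affirmatively and treats every order at once. Here $\varphi$ is Euler's function.

**Theorem 1.2.** *Let $p\ge C$ be a prime, let $a\in\mathbb F_p^\times$ have order $t$, and put $\ell=\min\{\varphi(t),\log p\}$. Then*
$$c\,\frac{\ell\,p^{2/\ell}}{\log 3\ell}\ \le\ T\ \le\ C\,\ell\,p^{2/\ell}(\log 3\ell)^5 .$$
*Moreover, if $s\ge1$ and $N\ge Cs\,\ell\,p^{2/\ell}(\log 3\ell)^5$, then*
$$\max_{y\in\mathbb F_p}|p\,\nu_N(y)-1|\le 2^{-s}. \tag{1.2}$$

In particular, $T\le C\log p\,(\log\log p)^5$ whenever $\varphi(t)\ge\log p$. Since $\varphi(t)\gg t/\log\log 3t$, we also get $T\le\log p\,(\log\log p)^{C}$ whenever $t\ge\log p$. We do not claim that the power $5$ is optimal.

Konyagin's original application was to Waring's problem modulo $p$. He proved the following statement with exponent $2+\varepsilon$ in place of $1+o(1)$.

**Corollary 1.3.** *Fix $\varepsilon>0$. If $\Gamma\le\mathbb F_p^\times$ is a subgroup with $|\Gamma|\ge\log p/(\log\log p)^{1-\varepsilon}$, then every element of $\mathbb F_p$ is a sum of at most $(\log p)^{1+o(1)}$ elements of $\Gamma$.*

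Some residue requires at least $\log p/\log(|\Gamma|+1)$ summands. Hence the exponent $1$ is optimal when $\log|\Gamma|=(\log p)^{o(1)}$.

For typical multipliers we can also identify the leading constant. Let $H(\mu)$ be the Shannon entropy of $\mu$.

**Theorem 1.4.** *Let $\varepsilon,\delta\in(0,1)$. There is a set $\mathcal E$ of primes with $\sum_{p\in\mathcal E}1/p<\infty$ such that, for every prime $p\notin\mathcal E$, all but at most $\varepsilon p$ multipliers $a$ satisfy*
$$(1-\varepsilon)\frac{\log p}{H(\mu)}\le T(\delta)\le(1+\varepsilon)\frac{\log p}{H(\mu)}.$$

This is an unconditional form of the cutoff theorem in [4]. Our exceptional set has Dirichlet density zero. We do not show that it has natural density zero, and we do not estimate the cutoff window.

### 1.2. About the proof

The proof of Theorem 1.2 resembles the scheme used by Feng and Feng [8] for self-similar measures, which builds on work of Breuillard and Varjú [3] and Varjú [15]. That scheme has two steps. First, a drop in dimension produces an algebraic number close to the parameter. Second, the conjugates of that number are realized as eigenvalues of a contraction, so that the Mahler measure becomes a loss of volume and forces entropy to grow [8, Section 6]. We prove an analogue of each step, with congruence modulo $p$ in place of closeness and covolume in place of entropy.

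A *lattice* is a discrete subgroup $\Lambda$ of a Euclidean space. We write $\operatorname{rk}\Lambda$ for its rank and $\det\Lambda$ for its covolume in its own span, with $\det\{0\}=1$. The Fourier coefficients of $\nu_n$ are governed by the lattice
$$L_n=\Big\{v\in\mathbb R^n:\ \text{for some }\xi\in\mathbb F_p,\ \ v_k\equiv \xi a^k/p \pmod 1\ \text{ for all }0\le k<n\Big\}.$$

The first ingredient says that a dense sublattice of $L_N$ produces an integer polynomial that vanishes at $a$ and has very small Mahler measure $M(\cdot)$.

**Theorem 1.5.** *Let $\ell>0$ and let $N\ge2\ell+1$ be an integer. Suppose that some subgroup $\Lambda\le L_N$ satisfies $\det\Lambda<p^{-\operatorname{rk}\Lambda/\ell}$. Then there is a nonzero $Q\in\mathbb Z[X]$ with*
$$\deg Q<\ell,\qquad Q(a)=0\ \text{ in }\mathbb F_p,\qquad M(Q)<p^{1/(N-1)}.$$

The second ingredient, used to prove the first, relates volume to Mahler measure.

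**Theorem 1.6.** *Let $\Lambda,\Lambda'$ be lattices of the same rank $r\ge1$. Let $\pi_0,\pi_1$ be linear maps between their spans, of operator norm at most $1$, that send $\Lambda$ into $\Lambda'$. Assume that $\pi_0$ is injective. If $A_0,A_1$ are the matrices of these maps in $\mathbb Z$-bases of $\Lambda$ and $\Lambda'$, then $Q(X)=\det(XA_0-A_1)$ is an integer polynomial of degree $r$, and*
$$M(Q)\le\frac{\det\Lambda}{\det\Lambda'}.$$

In [3, 8] a contraction is constructed from given conjugates. Here we go in the opposite direction. The contractions are the two maps $L_n\to L_{n-1}$ that delete an end coordinate, and the polynomial is constructed from them.

The idea of extracting a polynomial of small Mahler measure from a single short vector of $L_N$ is Konyagin's. It gives a bound for each Fourier coefficient separately, and summing over the $p$ coefficients costs the second factor $\log p$. Theorem 1.5 controls sublattices of every rank. This allows us to apply the reverse Minkowski theorem of Regev and Stephens-Davidowitz [12], which bounds the whole sum directly.

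Theorem 1.4 is proved separately. As in [4], we relate collisions of the chain to prime ideals in number fields. An inequality of Stark replaces the Riemann hypothesis, at the cost of a power of $\log\log p$. We remove this loss by running the chain slightly longer, a two-stage strategy also used in [7].

### 1.3. Structure of the article

Section 2 concerns Mahler measures and roots modulo $p$. Section 3 contains the facts we need about Fourier coefficients and lattices. Section 4 deduces Theorem 1.2 and Corollary 1.3 from Theorem 1.5. Sections 5 and 6 prove Theorems 1.5 and 1.6, and Section 7 proves Theorem 1.4.

## 2. Roots of integer polynomials modulo $p$

### 2.1. Mahler measure

For $Q=q\prod_{i=1}^d(X-\alpha_i)\in\mathbb C[X]$, set $M(Q)=|q|\prod_i\max\{1,|\alpha_i|\}$. This quantity is multiplicative and is at least $1$ on nonzero integer polynomials. By Landau's inequality it is at most the Euclidean norm of the coefficient vector; see [1, Section 1.6].

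Call $Q\in\mathbb Z[X]$ *essential* if it is irreducible, has positive degree, and is not, up to sign, $X$ or a cyclotomic polynomial.

**Lemma 2.1** (Dobrowolski [6]). *There is an absolute constant $c>0$ such that every essential $Q$ of degree $d$ satisfies $\log M(Q)\ge c(\log 3d)^{-3}$.*

### 2.2. Polynomials that vanish at a given residue

**Lemma 2.2.** *Let $p\ge3$, let $a\in\mathbb F_p^\times$ have order $t$, and put $\ell=\min\{\varphi(t),\log p\}$. If $0\ne Q\in\mathbb Z[X]$, $\deg Q<\ell$ and $Q(a)=0$ in $\mathbb F_p$, then*
$$\log M(Q)\ge \frac{c\log p}{\ell(\log 3\ell)^3}$$
*for an absolute constant $c>0$.*

*Proof.* If $p$ divides all coefficients of $Q$, then $M(Q)\ge p$. Otherwise we may replace $Q$ by an irreducible factor of positive degree that vanishes at $a$.

This factor is not $\pm X$, since $a\ne0$. If the $k$-th cyclotomic polynomial vanishes at $a$, then $t\mid k$, so its degree is at least $\varphi(t)\ge\ell$. Thus $Q$ is essential. When $\ell=\log p$, Lemma 2.1 gives the claim.

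Suppose that $\ell=\varphi(t)<\log p$. The resultant of $Q$ and $X^t-1$ is a nonzero integer divisible by $p$. Writing $Q=q\prod_i(X-\alpha_i)$, we obtain
$$p\le|q|^t\prod_i|\alpha_i^t-1|\le2^{\ell}M(Q)^t.$$
Hence $t\log M(Q)\ge(1-\log2)\log p$. Since $t\ll\varphi(t)\log(3\varphi(t))$, the claim follows. ∎

### 2.3. The average number of roots

The next lemma is needed only for Theorem 1.4. Given $n$, let $B_{p,n}$ be the set of $a\in\mathbb F_p^\times$ that are not roots of any cyclotomic polynomial of degree less than $n$. Since $\varphi(k)\ge\sqrt{k/2}$, this set omits $O(n^3)$ residues. Let $\rho_{p,n}(P)$ be the number of roots of $P$ in $B_{p,n}$.

**Lemma 2.3.** *Fix $D\ge1$ and $0<\alpha<\beta$. For all large $n$, every nonzero $P\in\mathbb Z[X]$ of degree less than $n$ with coefficients in $[-D,D]$ satisfies*
$$\sum_{\alpha n\le\log p\le\beta n}\frac{\rho_{p,n}(P)}{p}\ll_{D,\alpha,\beta}(\log n)^4 .$$

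*Proof.* For large $n$ all primes in the sum exceed $D$. Each root being counted is therefore a root of an essential factor of $P$. Since $M(P)\le D\sqrt n$, Lemma 2.1 shows that there are $O((\log n)^4)$ such factors.

Let $Q$ be one of them, of degree $d$, and let $K$ be the field generated by a root of $Q$. The discriminant $d_K$ divides $\operatorname{disc}Q$, and $|\operatorname{disc}Q|\le d^dM(Q)^{2d-2}$ by [11]. Thus
$$\log|d_K|\le\log|\operatorname{disc}Q|\ll d\log n.$$
Only $O(\log n)$ primes in our range divide $\operatorname{disc}Q$. Together they contribute $O(ne^{-\alpha n}\log n)=O(1)$ for the factor $Q$. The other primes in the range divide neither $\operatorname{disc}Q$ nor the leading coefficient of $Q$. For them, the roots of $Q$ modulo $p$ correspond to the prime ideals of $K$ of norm $p$.

By the Hadamard factorization, the completed zeta function of $K$, with its poles removed, has positive logarithmic derivative at real $s>1$ (Stark [13]). Consequently,
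$$-\frac{\zeta_K'}{\zeta_K}(s)\le\frac1{s-1}+\frac12\log|d_K|+O(d)\qquad(1<s\le2).$$
Take $s=1+1/n$. A prime ideal of norm $p$ in our range contributes at least $p^{-s}\log p\ge\alpha e^{-\beta}n/p$ to the left side. Hence $Q$ contributes $O(1+d\log n/n)$ to the sum in the lemma. Summing over the essential factors, whose degrees total less than $n$, proves the bound. ∎

## 3. Preliminaries on Fourier coefficients and lattices

### 3.1. Fourier coefficients

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$. For $\xi\in\mathbb F_p$, put
$$W_n(\xi)=\sum_{k=0}^{n-1}\|\xi a^k/p\|^2,\qquad \widehat{\nu_n}(\xi)=\sum_{y}\nu_n(y)e^{2\pi i\xi y/p}=\prod_{k=0}^{n-1}\widehat\mu(\xi a^k/p),$$
where $\widehat\mu(x)=\sum_j\mu(j)e^{2\pi ijx}$.

Fix distinct atoms $u,u'$ of $\mu$ and let $g=u-u'$. Then
$$|\widehat\mu(x)|^2\le1-2\mu(u)\mu(u')(1-\cos2\pi gx)\le1-16\mu(u)\mu(u')\|gx\|^2.$$
With $c_0=8\mu(u)\mu(u')$, this gives
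$$|\widehat{\nu_n}(\xi)|\le\exp\big(-c_0W_n(g\xi)\big). \tag{3.1}$$
When applying (3.1) we always assume $p>|g|$.

### 3.2. Lattices

**Theorem 3.1** (Regev and Stephens-Davidowitz [12, Theorem 1.2]). *Let $L\subset\mathbb R^n$ be a lattice all of whose sublattices have determinant at least $1$. Then*
$$\sum_{v\in L}e^{-\pi\tau^2|v|^2}\le\frac32,\qquad\text{where }\tau=10(\log n+2).$$

Fix $\kappa>0$ and define
$$G(\Lambda)=\log\det\Lambda+\kappa\operatorname{rk}\Lambda.$$
A subgroup of a lattice $L$ is *extremal* if it minimizes $G$ among all subgroups of $L$ and has the largest rank among the minimizers. It is a term of the canonical filtration of Stuhler [14] and Grayson [9]. The next lemma is the standard functoriality of that filtration, and we include a proof.

**Lemma 3.2.** *Let $\pi$ be a linear map of operator norm at most $1$ that sends a lattice $L$ into a lattice $L'$. If $A\le L$ and $B\le L'$ are extremal, then $\pi A\subset B$.*

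*Proof.* The quotient $L'/B$ is torsion-free, because passing to a finite index overgroup lowers $G$. Put $A'=A\cap\pi^{-1}(B)$ and $B'=B+\pi A$. Then $\pi$ induces an isomorphism $A/A'\to B'/B$ of free abelian groups, of rank $s$ say.

Choose $v_1,\dots,v_s\in A$ representing a basis of $A/A'$. The ratio $\det A/\det A'$ is the volume spanned by the $v_i$ modulo the span of $A'$. The ratio $\det B'/\det B$ is the volume spanned by the $\pi v_i$ modulo the span of $B$. The map induced by $\pi$ on these quotient spaces has norm at most $1$, so the second ratio is at most the first. Therefore
$$G(B')-G(B)\le G(A)-G(A')\le0.$$
Thus $B'$ is also a minimizer. Since $B$ has the largest rank among the minimizers, $s=0$. ∎

## 4. Proof of Theorem 1.2

In this section we assume Theorem 1.5.

*Proof of the upper bound.* Let $n=\lceil C_1\ell(\log3\ell)^3\rceil$, where $C_1$ is a large absolute constant. Then $n\ge2\ell+1$, and Lemma 2.2 excludes the polynomial in the conclusion of Theorem 1.5, applied with $N=n$. Hence every sublattice of $p^{1/\ell}L_n$ has determinant at least $1$.

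For each $\xi\ne0$ there is a nonzero $v\in L_n$ with $v_k\equiv\xi a^k/p \pmod 1$ and $|v|^2=W_n(\xi)$. Different $\xi$ give different vectors. Theorem 3.1 therefore yields
$$\sum_{\xi\ne0}e^{-KW_n(\xi)}\le\frac12,\qquad K=100\pi(\log n+2)^2p^{2/\ell}. \tag{4.1}$$

Let $j=\lceil sK/c_0\rceil$ and $N\ge jn$. We have $W_N(\xi)\ge\sum_{i<j}W_n(a^{in}\xi)$. By (3.1) and the inequality of arithmetic and geometric means,
$$|\widehat{\nu_N}(\xi)|\le\frac1j\sum_{i=0}^{j-1}\exp\big(-c_0jW_n(ga^{in}\xi)\big).$$
Multiplication by $ga^{in}$ permutes $\mathbb F_p^\times$. Since $s\ge1$, it follows from (4.1) that
$$\sum_{\xi\ne0}|\widehat{\nu_N}(\xi)|\le\sum_{\xi\ne0}e^{-sKW_n(\xi)}\le\Big(\sum_{\xi\ne0}e^{-KW_n(\xi)}\Big)^s\le2^{-s}.$$
Fourier inversion gives (1.2), because $jn\le Cs\,\ell\,p^{2/\ell}(\log3\ell)^5$. The case $s=1$ gives the upper bound for $T$. ∎

*Proof of the lower bound.* If $\ell=\log p$, then $\ell p^{2/\ell}=e^2\log p$, and (1.1) suffices. So assume that $d:=\varphi(t)=\ell<\log p$, and put $n=T$.

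Let $\zeta$ be a primitive $t$-th root of unity. Give $\mathbb Z[\zeta]$ the norm $|x|^2=\sum_\sigma|\sigma x|^2$, where $\sigma$ runs over the $d$ complex embeddings. This is a lattice of rank $d$ and determinant $\sqrt\Delta$, where $\Delta$ is the absolute value of the discriminant of $\mathbb Q(\zeta)$. By [16, Proposition 2.7],
$$\Delta^{1/d}=t\prod_{q\mid t}q^{-1/(q-1)},$$
the product being over primes. Splitting at $q=\log 3t$ and using Mertens' estimate gives $\sum_{q\mid t}\frac{\log q}{q-1}\le\log\log3t+O(1)$. Hence
$$\Delta^{1/d}\gg\frac{t}{\log 3t}\ge\frac{d}{\log3d}. \tag{4.2}$$

The ring homomorphism $\mathbb Z[\zeta]\to\mathbb F_p$ with $\zeta\mapsto a$ sends $S=\sum_{k<n}b_k\zeta^k$ to a random variable with law $\nu_n$. We have $\mathbb E|S-\mathbb ES|^2=nd\operatorname{Var}(\mu)$. So with probability at least $1/2$, the point $S$ lies in a fixed ball of radius $R=(2nd\operatorname{Var}(\mu))^{1/2}$. By the definition of $T$, this ball contains at least $p/4$ lattice points.

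The basis $1,\zeta,\dots,\zeta^{d-1}$ consists of vectors of length $\sqrt d$. Its centred Gram–Schmidt box is therefore a fundamental domain contained in the ball of radius $d/2$. Comparing volumes, we find
$$\frac p4\le\Delta^{-1/2}\Big(\frac{2\pi e(R+d/2)^2}{d}\Big)^{d/2}\le\Delta^{-1/2}\big(C(n+d)\big)^{d/2}.$$
By (1.1), $d<\log p\le Cn$. Thus $n\ge c\,p^{2/d}\Delta^{1/d}$, and (4.2) completes the proof. ∎

*Proof of Corollary 1.3.* We may assume $\varepsilon<1$. Let $a$ generate $\Gamma$, and let $\mu$ be uniform on $\{0,1\}$. The hypothesis gives $\ell\ge\log p/(\log\log p)^{1-\varepsilon/2}$ for large $p$, so $p^{2/\ell}=(\log p)^{o(1)}$. By (1.2) with $s=1$, there is $N\le(\log p)^{1+o(1)}$ such that every residue is a subset sum of $1,a,\dots,a^{N-1}$. ∎

**Remark 4.1.** Lehmer's conjecture would replace the bound in Lemma 2.1 by a constant. The same proof would then give $T\le C\log p\,(\log\log p)^2$ whenever $\varphi(t)\ge\log p$.

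## 5. Proof of Theorem 1.5

Take $\kappa=(\log p)/\ell$ in the definition of $G$.

**Extremal sublattices.** For any subgroup $\Lambda\le L_n$, the group $\Lambda\cap\mathbb Z^n$ has index $1$ or $p$ in $\Lambda$. Hence $p^2(\det\Lambda)^2$ is a positive integer. In particular,
$$\det\Lambda\ge1/p, \tag{5.1}$$
and $G$ attains its minimum on the subgroups of $L_n$. Choose an extremal subgroup $\Lambda_n\le L_n$, and put
$$F(n)=G(\Lambda_n),\qquad r_n=\operatorname{rk}\Lambda_n .$$
The hypothesis of the theorem says that $F(N)<0$.

For $n\ge2$, let $\pi_0,\pi_1\colon\mathbb R^n\to\mathbb R^{n-1}$ delete the last and the first coordinate, respectively. Both have norm $1$ and send $L_n$ into $L_{n-1}$. By Lemma 3.2,
$$\pi_0\Lambda_n\subset\Lambda_{n-1},\qquad\pi_1\Lambda_n\subset\Lambda_{n-1}. \tag{5.2}$$

**Comparing consecutive lengths.** All these lattices consist of rational vectors, so $\pi_0$ is injective on $\Lambda_n$ exactly when it is injective on the span of $\Lambda_n$. There are two cases.

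(i) Suppose that $\pi_0$ is injective on $\Lambda_n$. Then $\det\pi_0\Lambda_n\le\det\Lambda_n$. Together with (5.2), this gives
$$F(n)\ge F(n-1),\qquad r_n\le r_{n-1}.$$

(ii) Suppose that $\pi_0$ is not injective on $\Lambda_n$. Its kernel $\Lambda^0\le\Lambda_n$ has rank one. A vector of $L_n$ with first coordinate $0$ is integral, so $\det\Lambda^0\ge1$. Since $\pi_0$ is the orthogonal projection along $\Lambda^0$, we have $\det\Lambda_n=\det\Lambda^0\cdot\det\pi_0\Lambda_n$. Together with (5.2), this gives
$$F(n)\ge F(n-1)+\kappa,\qquad r_n\le r_{n-1}+1.$$

In both cases $F(n)\ge F(n-1)$, so $F(n)<0$ for every $n\le N$. By (5.1), it follows that
$$1\le r_n<\ell\qquad(1\le n\le N). \tag{5.3}$$

**A step at which the rank is unchanged.** Define
$$\Psi(n)=F(n)-\tfrac\kappa2r_n=\log\det\Lambda_n+\tfrac\kappa2r_n .$$
Then $\Psi(1)\ge-\log p$ and $\Psi(N)<0$. So there is $n$ with $2\le n\le N$ and
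$$\Psi(n)-\Psi(n-1)<\frac{\log p}{N-1}\le\frac\kappa2. \tag{5.4}$$
In case (ii), the left side would be at least $\kappa/2$. The same would hold in case (i) if $r_n<r_{n-1}$. Therefore $\pi_0$ is injective on $\Lambda_n$, and $r_n=r_{n-1}$.

**The polynomial.** By (5.2), Theorem 1.6 applies to the maps $\pi_0,\pi_1\colon\Lambda_n\to\Lambda_{n-1}$. It gives an integer polynomial $Q(X)=\det(XA_0-A_1)$ of degree $r_n$, and $r_n<\ell$ by (5.3). Moreover, by (5.4),
$$\log M(Q)\le\log\frac{\det\Lambda_n}{\det\Lambda_{n-1}}=\Psi(n)-\Psi(n-1)<\frac{\log p}{N-1}.$$

It remains to show that $Q(a)=0$ in $\mathbb F_p$. Define a homomorphism $\chi\colon\Lambda_{n-1}\to\mathbb F_p$ by $\chi(v)=pv_0\bmod p$. It is nonzero, since otherwise $\Lambda_{n-1}\subset\mathbb Z^{n-1}$ and $F(n-1)\ge0$. By the definition of $L_n$,
$$\chi(\pi_1v)=a\,\chi(\pi_0v)\qquad(v\in\Lambda_n).$$
Thus the values of $\chi$ on the chosen basis of $\Lambda_{n-1}$ form a nonzero row vector $w$ over $\mathbb F_p$ with $w(aA_0-A_1)=0$. Hence $Q(a)=0$ in $\mathbb F_p$. ∎

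## 6. Proof of Theorem 1.6

The matrices $A_0,A_1$ are integral and $\det A_0\ne0$, so $Q$ is an integer polynomial of degree $r$.

Let $U_0,U_1$ be the matrices of $\pi_0,\pi_1$ in orthonormal bases of the two spans. A change of bases gives
$$\det(XU_0-U_1)=\pm\frac{\det\Lambda'}{\det\Lambda}\,Q(X). \tag{6.1}$$

By Schur's theorem there is a complex unitary matrix $V$ such that $S=V^*U_0^{-1}U_1V$ is upper triangular. Write $U_0V=ZR$, with $Z$ unitary and $R$ upper triangular. Then
$$Z^*U_0V=R,\qquad Z^*U_1V=RS.$$
Both matrices are upper triangular and have operator norm at most $1$. Their diagonal entries, say $\alpha_i$ and $\beta_i$ respectively, therefore have modulus at most $1$.

Up to a factor of modulus $1$, the left side of (6.1) equals $\prod_i(\alpha_iX-\beta_i)$. Its Mahler measure is
$$\prod_{i=1}^r\max\{|\alpha_i|,|\beta_i|\}\le1.$$
By (6.1), $M(Q)\le\det\Lambda/\det\Lambda'$. This proves Theorem 1.6, and so completes the proofs of Theorems 1.5 and 1.2. ∎

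## 7. Proof of Theorem 1.4

For a word $w=(w_0,\dots,w_{n-1})$ of integers, write $P_w(X)=\sum_kw_kX^k$. We first show that for most $a$, a short run of the chain already shrinks every nontrivial Fourier coefficient by a power of $\log p$.

**Proposition 7.1.** *For each $\eta>0$ there is $c_\eta>0$ with the following property. As $p\to\infty$, all but $o(p)$ multipliers $a$ satisfy*
$$\max_{\xi\ne0}|\widehat{\nu_m}(\xi)|\le(\log p)^{-c_\eta},\qquad m=\lceil\eta\log p\rceil .$$

*Proof.* Let $n=\lfloor m/2\rfloor$. Let $\theta$ be the binomial law with parameters $J$ and $1/3$, where $J=J(\eta)$ is so large that every atom has mass at most $e^{-3/\eta}$. Since $1-u\ge e^{-9u}$ on $[0,8/9]$,
$$|\widehat\theta(x)|^2=\big(1-\tfrac89\sin^2\pi x\big)^J\ge e^{-C_2\|x\|^2},\qquad C_2=8\pi^2J.$$

Let $w,w'$ be independent with law $\theta^{\otimes n}$. For large $p$ we have $\mathbb P(w=w')\le e^{-3n/\eta}\le1/p$. If $w\ne w'$ and $p>J$, then $P_w-P_{w'}$ has at most $n-1$ roots modulo $p$. By Parseval's identity,
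$$\sum_{a\ne0}\sum_\xi e^{-C_2W_n(\xi)}\le p\sum_{a\ne0}\mathbb P\big(P_w(a)=P_{w'}(a)\big)\le pn.$$
Hence all but $p/n$ multipliers satisfy
$$\sum_\xi e^{-C_2W_n(\xi)}\le n^2. \tag{7.1}$$
After discarding at most $n^7$ more, we may assume that the sums $\sum_{i\in I}a^i$ are distinct as $I$ runs over the three-element subsets of $\{0,\dots,n-1\}$.

Fix such an $a$ and let $\xi\ne0$. The residues $\xi_I=\xi\sum_{i\in I}a^i$ are distinct. The triangle inequality gives
$$W_n(\xi_I)^{1/2}\le\sum_{i\in I}W_n(a^i\xi)^{1/2}\le3W_m(\xi)^{1/2}.$$
So (7.1) implies $\binom n3e^{-9C_2W_m(\xi)}\le n^2$. Thus $W_m(\xi)\gg_\eta\log\log p$ for every $\xi\ne0$, and (3.1) finishes the proof. ∎

*Proof of Theorem 1.4.* Write $H=H(\mu)$. Finitely many primes may be added to $\mathcal E$, so we may take $p$ large throughout.

The lower bound holds for every $a$. Indeed, let $n=\lfloor(1-\varepsilon)\log p/H\rfloor$. By the law of large numbers, with probability $1-o(1)$ the word $(b_0,\dots,b_{n-1})$ lies in a fixed set of size at most $e^{nH(1+\varepsilon)}=o(p)$. So the distance from $\nu_n$ to the uniform measure tends to $1$.

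For the upper bound, fix $\eta>0$ with $(1+\eta)^2+\eta H<1+\varepsilon$. Set
$$\mathcal P_j=\{p:\ (1+\eta)^{j-1}<\log p\le(1+\eta)^j\},\qquad n_j=\lceil(1+\eta)^{j+1}/H\rceil .$$
For $p\in\mathcal P_j$ and $n=n_j$, let
$$R_p=\mathbb E\big[\mathbf 1_{w\ne w'}\,\rho_{p,n}(P_w-P_{w'})\big],$$
where now $w,w'$ are independent with law $\mu^{\otimes n}$. Lemma 2.3 gives
$$\sum_{p\in\mathcal P_j}\frac{R_p}p\ll_{\mu,\eta}(\log n_j)^4 .$$
Let $\mathcal E$ consist of the primes $p\in\mathcal P_j$ with $R_p>(\log n_j)^6$, over all large $j$. Since $\log n_j\asymp_{\mu,\eta} j$, we have $\sum_{p\in\mathcal E}1/p\ll1+\sum_jj^{-2}<\infty$.

Now let $p\in\mathcal P_j\setminus\mathcal E$ and $n=n_j$. Call a word $w$ *typical* if $\mu^{\otimes n}(w)\le e^{-nH/(1+\eta)}$. Typical words have total mass $1-o(1)$, and each has mass at most $1/p$. Let $\nu'_a$ be the image under $w\mapsto P_w(a)$ of the restriction of $\mu^{\otimes n}$ to typical words. Applying Parseval's identity and separating the terms with $w=w'$, we get
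$$\sum_{a\in B_{p,n}}\sum_\xi|\widehat{\nu'_a}(\xi)|^2\le p(1+R_p).$$
Hence all but $o(p)$ multipliers satisfy both the conclusion of Proposition 7.1 and
$$\sum_\xi|\widehat{\nu'_a}(\xi)|^2\le(\log n)^7.$$

Fix such an $a$. Let $m=\lceil\eta\log p\rceil$ and let $\lambda$ be the law of $a^nX_m$, so that $\nu_{n+m}=\nu_n*\lambda$. By the Cauchy–Schwarz inequality and Parseval's identity,
$$\Big(\sum_y\Big|\nu'_a*\lambda(y)-\frac{\nu'_a(\mathbb F_p)}p\Big|\Big)^2\le\sum_{\xi\ne0}|\widehat{\nu'_a}(\xi)|^2|\widehat\lambda(\xi)|^2\le(\log n)^7(\log p)^{-2c_\eta}=o(1).$$
The nonnegative measure $\nu_n-\nu'_a$ has mass $o(1)$. So the distance from $\nu_{n+m}$ to the uniform measure is $o(1)$. For large $p$ it follows that
$$T(\delta)\le n+m\le\big((1+\eta)^2+\eta H\big)\frac{\log p}H+2\le(1+\varepsilon)\frac{\log p}H. \qquad∎$$
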